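\documentclass[11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IE}{{\mathbb E}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\Po}{{\mathtt P}_{\omega}}
\newcommand{\Eo}{{\mathtt E}_{\omega}}
\newcommand{\Cl}{{\mathcal C}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\Vc}{{\mathcal V}}
\newcommand{\Lc}{{\mathcal L}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\1}[1]{{\mathbf 1}\{#1\}}
\newcommand{\qed}{\hfill$\Box$\par\medskip}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{df}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

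\title{A conditional quenched CLT for random walks among\\ integrable random conductances on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We condition the random walk among stationary ergodic conductances on $\Z^d$, $d\ge2$, to keep its first coordinate positive up to time~$n$. We assume only that the conductances have finite mean, that the positive ones form a unique infinite cluster, and that the effective variance of the first coordinate is not zero. We find the exact quenched asymptotics of the probability of the conditioning event, and prove that the rescaled conditioned walk converges to a linear image of a Brownian meander and an independent Brownian motion. If conductances may vanish, the convergence holds provided the excursion from the origin into the half-space has infinite expected length. The convergence was previously known for uniformly elliptic conductances. Along the way we prove, in every dimension, that a finite first moment suffices for the unconditioned quenched functional CLT.
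\\[.3cm]\textbf{Keywords:} random conductance model, Brownian meander, quenched invariance principle, ladder epochs, reversibility
\\[.3cm]\textbf{AMS subject classifications:} 60K37, 60F17, 60J10
\end{abstract}

\section{Introduction and results}
\label{s_intro}

The random conductance model is the reversible walk on $\Z^d$ whose jump probabilities are proportional to random weights placed on the edges; see the surveys \cite{Bis,And}. If the weights are stationary, ergodic and integrable, a CLT holds after averaging over them \cite{KV,DFGW}. The \emph{quenched} functional CLT, for almost every fixed realization of the weights, is known for percolation clusters \cite{SS,BB,MP} and for general i.i.d.\ weights \cite{ABDH}. For ergodic weights it was proved in $d\le2$ when the weights and their inverses are integrable \cite{Bis}. In $d\ge3$ it was proved when they have moments of orders $p$ and $q$ respectively, with $1/p+1/q<2/d$ in \cite{ADS} (see also \cite{DNS}) and with $1/p+1/q<2/(d-1)$ in \cite{BS}. It can fail if $p,q<1$ \cite{BBT}, and $p=q=1$ has been expected to be the right condition in all dimensions, see \cite[Section~3.1]{And}.

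Our subject is the walk conditioned to stay in a half-space. For sums of i.i.d.\ variables the scaling limit is the Brownian meander \cite{Igle,Bol}. There are extensions to cones \cite{DW}, and related limit theorems for Markov walks with a spectral gap \cite{GLL}. For random conductances, the quenched convergence to the meander was obtained in $d=1$ by Gallesco and Popov \cite{GP}, and in $d\ge2$ by Gallesco, Gantert, Popov and Vachkovskaia \cite{GGPV}. The latter paper assumes uniform ellipticity, and to our knowledge it is the only earlier result of this kind for $d\ge2$. Its proof rests on uniform Gaussian heat kernel bounds, which can fail already for bounded i.i.d.\ conductances. Here we remove ellipticity altogether: we need only the assumptions of the averaged CLT.

Let us describe the setting. The \emph{environment} is a family $\omega=(\omega_{x,y})$ of numbers in $[0,\infty)$, indexed by the unordered nearest-neighbour edges of $\Z^d$, $d\ge2$. Its law $\IP$, with expectation $\IE$, is stationary and ergodic under the translations $(\theta_x)_{x\in\Z^d}$. An edge is \emph{open} if its conductance is positive. Put $\pi_x=\sum_{y\sim x}\omega_{x,y}$. We make two assumptions.

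\medskip
\textbf{Condition C.} $\IP$-a.s., there is exactly one infinite open cluster $\Cl$.

\smallskip
\textbf{Condition M.} $\IE[\pi_0]<\infty$.
\medskip

\noindent
Condition C is automatic when all conductances are positive. For $x\in\Cl$, let $\Po^x$ and $\Eo^x$ be the law and expectation of the Markov chain $X=(X_1,\dots,X_d)$ started at $x$, with transition probabilities $p_\omega(y,z)=\omega_{y,z}/\pi_y$. The superscript is dropped when $x=0$. Let $\IP_0=\IP[\,\cdot\mid0\in\Cl]$, let $\IQ$ be the probability measure with density proportional to $\pi_0$ with respect to $\IP_0$, and let $\bP=\IQ(d\omega)\Po$. The averaged CLT \cite{KV,DFGW} (see also \cite{Bis,BBOS}) says that, under Conditions C and M, there is a nonnegative definite matrix $\Sigma$ such that
\begin{equation}
\label{annealed}
n^{-1/2}X(n)\ \Longrightarrow\ \mathcal N(0,\Sigma)\qquad\text{under }\bP .
\end{equation}

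Denote by $(Z^n(t),t\ge0)$ the linear interpolation of $k/n\mapsto n^{-1/2}X(k)$, by $W_\Sigma$ the Brownian motion with covariance matrix $\Sigma$, and set
\[
\Lambda_n=\{X_1(k)>0\text{ for }k=1,\dots,n\}.
\]
Suppose that $\sigma^2:=\Sigma_{11}>0$. Then $W_\Sigma=\sigma^{-1}(\Sigma\be_1)W_1+W'$, where $\be_1,\dots,\be_d$ is the canonical basis, $W_1$ is a standard real Brownian motion, and $W'$ is an independent Brownian motion in the hyperplane $\{x_1=0\}$. Replacing $W_1$ by a standard Brownian meander $W^+$, independent of $W'$, we define
\[
W_\Sigma^+(t)=\sigma^{-1}(\Sigma\be_1)W^+(t)+W'(t),\qquad 0\le t\le1 .
\]
If $D$ is a linear map preserving the half-space $\{x_1>0\}$ and $DW_\Sigma$ is a standard Brownian motion, then $DW_\Sigma^+$ has the product law of a meander and a $(d-1)$-dimensional Brownian motion. This is the form of the limit in \cite{GGPV}. Our main result is the following.

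\begin{theo}
\label{Theocond}
Assume Conditions C and M, and that $\sigma^2=\Sigma_{11}>0$. There is a function $V\ge0$ with $\int V\,d\IQ=1$ such that, for $\IP_0$-a.e.\ $\omega$:
\begin{itemize}
\item[(i)] $\displaystyle\lim_{n\to\infty}\sqrt n\,\Po[\Lambda_n]=\frac{\sigma}{\sqrt{2\pi}}\,V(\omega)$;
\item[(ii)] if $V(\omega)>0$, the law of $Z^n$ under $\Po[\,\cdot\mid\Lambda_n]$ converges weakly on $C([0,1],\R^d)$ to the law of $W_\Sigma^+$;
\item[(iii)] if $V(\omega)=0$, then $\sum_n\Po[\Lambda_n]<\infty$.
\end{itemize}
Suppose moreover that $\{x_1>0\}$ contains $\IP$-a.s.\ at most one infinite open cluster. Then, $\IP_0$-a.s., $V(\omega)>0$ if and only if the origin is the starting point of an infinite self-avoiding open path whose other vertices lie in $\{x_1>0\}$. In particular, $V>0$ a.s.\ if all conductances are positive.
\end{theo}

If there is no such path, the conditioned walk is confined to a finite set (or $\Lambda_n$ has probability zero), so that (ii) cannot hold. Condition~M cannot be replaced by any weaker assumption on the tails of the conductances, see Section~\ref{s_sharp}.

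The matrix $\Sigma$ is positive definite if the inverse conductances are integrable \cite{DFGW,Bis}, and also for supercritical i.i.d.\ conductances with finite mean \cite{ABDH}. In the i.i.d.\ case the infinite cluster of a half-space is unique \cite{BGN}. This gives

\begin{cor}
The convergence in Theorem~\ref{Theocond}\,(ii) holds, with $\Sigma$ positive definite,
\begin{itemize}
\item[(a)] for a.e.\ $\omega$, if $\IE[\omega_{0,x}]<\infty$ and $\IE[1/\omega_{0,x}]<\infty$ for $x\sim0$;
\item[(b)] for a.e.\ $\omega$ in which the origin is joined to infinity through $\{x_1>0\}$, if the conductances are i.i.d., have finite mean, and $\IP[\omega_{0,\be_1}>0]$ exceeds the bond percolation threshold.
\end{itemize}
\end{cor}

The proof of Theorem~\ref{Theocond} requires the unconditioned quenched CLT, which was not available in this generality. We prove it as well.

\begin{theo}
\label{Theoquen}
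Under Conditions C and M, for $\IP_0$-a.e.\ $\omega$ the law of $Z^n$ under $\Po$ converges weakly on $C(\R_+,\R^d)$ to the law of $W_\Sigma$.
\end{theo}

Here $\Sigma$ may be degenerate, and nothing is assumed about small conductances. By the ergodic theorem, the $n$th jump time of the constant speed or the variable speed walk is a.s.\ asymptotic to a positive constant times~$n$. So Theorem~\ref{Theoquen} carries over to both continuous-time walks. In particular, it shows that $p=q=1$ is indeed sufficient in every dimension.

We use neither heat kernel bounds nor sublinearity of the corrector. Instead, we observe the environment at the times when a coordinate of the walk reaches a new minimum, and show that this \emph{ladder chain} has an absolutely continuous invariant law. Its ergodic sums turn out to be nonnegative harmonic functions in half-spaces. The almost sure linear growth of these functions therefore follows from a pointwise ergodic theorem.

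Several ingredients have well-known precedents. For sums of i.i.d.\ variables, the harmonic function is the renewal function of the ladder heights, and the time reversal below is the duality lemma of \cite[Chapter~XII]{Fel}. Harmonic functions in half-spaces were constructed by other means, for uniformly elliptic equations, in \cite{FR}. Section~\ref{s_quen} follows the perturbed test function method of \cite{PSV}. Restarting the conditioned walk once it is far from the boundary is the strategy of \cite{GGPV} and \cite{DW}, and \cite{GGPV} also uses sites at which the CLT holds uniformly.

Section~\ref{s_aux} contains the construction of the harmonic functions and two estimates derived from it. Theorem~\ref{Theoquen} is proved in Section~\ref{s_quen}, and Theorem~\ref{Theocond} in Section~\ref{s_cond}. The letter $\gamma$ stands for a finite positive constant, whose value may change from one proof to the next.

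\section{Auxiliary results}
\label{s_aux}

We write $\la f\ra=\int f\,d\IQ$ and $\la f,g\ra=\la fg\ra$. Unless stated otherwise, ``a.e.'' refers to $\IQ$, which is equivalent to $\IP_0$. A property that holds a.e.\ holds, for $\IP$-a.e.\ $\omega$, at all the environments $\theta_x\omega$, $x\in\Cl$. We use this without further mention.

Let $\xi_k=\theta_{X(k)}\omega$ and $Pf(\omega)=\Eo[f(\xi_1)]$. Stationarity of $\IP$ and the symmetry $\pi_xp_\omega(x,y)=\pi_yp_\omega(y,x)$ give, for every $n$,
\begin{equation}
\label{reversal}
\big(\xi_{n-k},X(n-k)-X(n)\big)_{0\le k\le n}\ \overset{\rm law}{=}\ \big(\xi_k,X(k)\big)_{0\le k\le n}\qquad\text{under }\bP .
\end{equation}
The stationary chain $(\xi_k)$ is ergodic. Indeed, if a set of environments is closed under its steps, then this set contains $\theta_x\omega$ either for all $x\in\Cl$ or for none, and the first alternative is a translation invariant event.

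Besides Birkhoff's theorem, we use two classical ergodic theorems, see \cite{Kre}.
\begin{itemize}
\item (Hopf.) If a Markov kernel $S$ has an invariant probability $\mu$ and $f\in L^1(\mu)$, then $r^{-1}\sum_{j<r}S^jf$ converges $\mu$-a.e.\ and in $L^1(\mu)$.
\item (Chacon--Ornstein.) If $T$ is a positive contraction of $L^1$ and $f,g\in L^1$ are nonnegative, then $\sum_{j\le r}T^jf\big/\sum_{j\le r}T^jg$ has a finite limit a.e.\ on $\{g>0\}$.
\end{itemize}
For $0\le f\in L^1(\IQ)$ and a.e.\ $\omega$ we have
\begin{equation}
\label{ergL1}
\lim_{n\to\infty}\Eo\Big[\sup_{t\le t_0}\Big|\frac1n\sum_{k<nt}f(\xi_k)-t\la f\ra\Big|\Big]=0\qquad\text{for all }t_0>0 .
\end{equation}
Indeed, for fixed $t$, Birkhoff's theorem gives $\Po$-a.s.\ convergence and Hopf's theorem for $P$ gives convergence of the expectations. Scheff\'e's lemma and monotonicity in $t$ then give \eqref{ergL1}.

In the rest of this section $\Sigma\ne0$, and
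\[
\Vc=\big\{v\in\{-1,0,1\}^d:\ v\cdot\Sigma v>0\big\}.
\]
If $\Sigma_{ii}>0$, then $\Vc$ contains $\be_i$ and, for each $j\ne i$, at least one of $\be_i\pm\be_j$. Hence $\Vc$ spans $\R^d$, and $\|x\|:=\max_{v\in\Vc}v\cdot x$ is a norm, which we use from now on.

Fix $v\in\Vc$. We call $\ell(x)=v\cdot x$ the \emph{level} of $x$, and write
\[
\ell_k=\ell(X(k)),\qquad T_j=\inf\{k\ge0:\ell_k=j\},\qquad\hat\tau=\inf\{k\ge1:\ell_k\le0\},
\]
with $T_\infty=\infty$. The level changes by at most one at each step. By \eqref{annealed}, each of the invariant events $\{\sup_k\ell_k=\infty\}$ and $\{\inf_k\ell_k=-\infty\}$ has $\bP$-probability at least $1/2$, hence~$1$. So the walk a.s.\ visits every level.

For measurable $f\ge0$ and $1\le m\le\infty$, define
\[
P_\pm f(\omega)=\Eo[f(\xi_1);\ \ell_1=\pm1],\qquad
G_mf(\omega)=\Eo\Big[\sum_{k<T_{-1}\wedge T_m}f(\xi_k)\1{\ell_k=0}\Big].
\]
By \eqref{reversal}, $\la f,P_+g\ra=\la P_-f,g\ra$ and $\la f,G_mg\ra=\la G_mf,g\ra$. Thus the operators
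\[
S=G_\infty P_-,\qquad S^*=P_+G_\infty
\]
are adjoint to each other. The first is the Markov kernel of the ladder chain $(\xi_{T_{-j}})_{j\ge0}$, that is, $S^jf(\omega)=\Eo[f(\xi_{T_{-j}})]$. Since $S1=1$, the second is a positive contraction of $L^1(\IQ)$ that preserves integrals. For $j\ge0$,
\begin{equation}
\label{dual}
S^{*j}f(\omega)=\Eo\Big[\sum_{k<\hat\tau}f(\xi_k)\1{\ell_k=j}\Big].
\end{equation}
For $j\le1$ this is the definition. For larger $j$, cut a path of length $k<\hat\tau$ ending at level $j$ at its last visits to the levels $0,1,\dots,j$. The piece starting at level $i$ stays strictly above $i$ and ends at level $i+1$. Conversely, any concatenation of such pieces arises in this way exactly once.

Our first lemma provides an invariant law for the ladder chain.

\begin{lm}
\label{Lem_inv}
There is a function $V=V_v\ge0$ such that
\[
\la V\ra=1,\qquad S^*V=V,\qquad \beta=\beta_v:=\la V,G_\infty V\ra\in[1,\infty).
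\]
\end{lm}
\textit{Proof.}
For $m\ge1$ let $q_m(\omega)=\Po[T_m<\hat\tau]$ and $c_m=\la q_m\ra$. We first bound $c_m$ from below. Let $I_k$ be the indicator that, after time $k$, the walk hits level $\ell_k+m$ before returning to level $\ell_k$. Its mean under $\bP$ is $c_m$. If $\ell_{m^2}\ge2m$, then $I_k=1$ whenever $k$ is the last visit before $T_{2m}$ to one of the levels $0,\dots,m$, and all these times are less than $m^2$. So $m^2c_m\ge m\,\bP[\ell_{m^2}\ge2m]$. As $c_m$ is nonincreasing, \eqref{annealed} yields
\begin{equation}
\label{cm}
1/c_m\le\gamma m\qquad\text{for all }m\ge1 .
\end{equation}

Decomposing at the last visit to level $0$ before $T_{-1}\wedge T_m$, we get
\[
G_mq_m=\Po[T_m<T_{-1}],\qquad G_mP_-1=\Po[T_{-1}<T_m]=1-G_mq_m .
\]
The first of these identities gives $q_{m+1}=P_+G_mq_m$. Together with the second, this gives
\[
c_{m+1}=\la q_m,G_mP_-1\ra=c_m-\la q_m,G_mq_m\ra .
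\]
Put $w_m=q_m/c_m$. Then $\la w_m\ra=1$ and, by \eqref{cm},
\begin{equation}
\label{energy}
\sum_{m=1}^n\la w_m,G_mw_m\ra=\sum_{m=1}^n\frac{c_m-c_{m+1}}{c_m^2}\le\sum_{m=1}^n\Big(\frac1{c_{m+1}}-\frac1{c_m}\Big)\le2\gamma n .
\end{equation}
Since $G_mw_m\ge w_m$, the averages $\bar w_n=n^{-1}\sum_{m=1}^nw_m$ are bounded in $L^2(\IQ)$. Let $V$ be a weak limit of $\bar w_n$ along a subsequence. Then $V\ge0$ and $\la V\ra=1$.

Let $f\ge0$ be bounded and $K<\infty$. For $m\ge K$ we have $w_{m+1}\ge q_{m+1}/c_m\ge P_+G_Kw_m$, and so $\la f,w_{m+1}\ra\ge\la G_KP_-f,w_m\ra$. The function $G_KP_-f$ is bounded by $\sup f$. Averaging over $m$ and passing to the limit gives $\la f,V\ra\ge\la G_KP_-f,V\ra$. Letting $K\to\infty$ we obtain $V\ge S^*V$. Both sides have integral $1$, so they are equal.

It remains to bound $\beta$. On vectors $(f_0,\dots,f_{K-1})\in L^2(\IQ)^K$, with the convention $f_{-1}=f_K=0$, consider the operator
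\[
(\mathcal P_Kf)_i(\omega)=\Eo[f_{i+\ell_1}(\xi_1)] .
\]
It is self-adjoint by \eqref{reversal}, and a contraction by Jensen's inequality. For $s\in(0,1)$, let $G_{K,s}$ be the $(0,0)$ entry of $(I-s\mathcal P_K)^{-1}$. This is a bounded nonnegative definite operator on $L^2(\IQ)$. Its quadratic form is therefore convex and weakly lower semicontinuous. Explicitly, $G_{K,s}$ is obtained by inserting the factor $s^k$ in the definition of $G_K$, so $G_{K,s}w_m\le G_mw_m$ for $m\ge K$. By \eqref{energy},
\[
\la V,G_{K,s}V\ra\le\limsup_{n\to\infty}\frac1n\sum_{m=1}^n\la w_m,G_{K,s}w_m\ra\le2\gamma .
\]
Monotone convergence as $s\uparrow1$ and $K\uparrow\infty$ gives $\beta\le2\gamma$. Finally, $\beta\ge\la V^2\ra\ge1$.
\qed

Set $\eta=G_\infty V$. Then $P_+\eta=V$ and $\la V,\eta\ra=\beta$. For $r,j\in\Z$ and $x\in\Cl$ define
\[
H(\omega,r)=\sum_{0\le i<r}S^i\eta(\omega),\qquad h_j(x)=H\big(\theta_x\omega,\ell(x)-j\big).
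\]
In particular $h_j=0$ on $\{\ell\le j\}$. For a function $u$ on $\Cl$, write $\Lc u(x)=\sum_yp_\omega(x,y)(u(y)-u(x))$.

\begin{lm}
\label{Lem_harm}
$\IP$-a.s., the functions $h_j$ are finite, $h_{j-1}\ge h_j\ge0$, and
\begin{equation}
\label{tanaka}
\Lc h_j(x)=V(\theta_x\omega)\1{\ell(x)=j}\qquad\text{for all }j\in\Z,\ x\in\Cl .
\end{equation}
\end{lm}
\textit{Proof.}
Let $g_j(x)=0$ if $\ell(x)<j$, and otherwise let
\[
g_j(x)=S^{\ell(x)-j}\eta(\theta_x\omega)=\Eo^x\Big[\sum_{k<T_{j-1}}V(\xi_k)\1{\ell_k=j}\Big].
\]
The second equality is the strong Markov property at $T_j$. We have $h_j=\sum_{i>j}g_i$, and this sum has finitely many nonzero terms at each point.

Since $\la V,\eta\ra<\infty$, a.s.\ $g_j(z)<\infty$ at every $z\in\Cl$ with $\ell(z)=j$ and $V(\theta_z\omega)>0$. If $g_j(x)>0$, some such $z$ is joined to $x$ by an open path in $\{\ell\ge j\}$. Then $g_j(z)$ is at least $g_j(x)$ times the probability that the walk from $z$ follows that path. Hence $g_j$ is finite everywhere.

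On $\{\ell\ge j\}$, the Markov property gives $\Lc g_j(x)=-V(\theta_x\omega)\1{\ell(x)=j}$. If $\ell(x)=j-1$, then $\Lc g_j(x)=P_+\eta(\theta_x\omega)=V(\theta_x\omega)$. At lower levels $\Lc g_j=0$. Thus
\[
\Lc g_j(x)=V(\theta_x\omega)\big(\1{\ell(x)=j-1}-\1{\ell(x)=j}\big),
\]
and \eqref{tanaka} follows by summation.
\qed

The next lemma shows that these functions grow linearly. Some care is needed because $V$ may vanish on a set of positive measure.

\begin{lm}
\label{Lem_growth}
If $f\ge0$ is bounded, or if $f=\eta$, then $r^{-1}\sum_{j<r}S^jf\to\la V,f\ra$ $\IQ$-a.e. In particular,
\begin{equation}
\label{growth}
\lim_{r\to\infty}H(\omega,r)/r=\beta\qquad\text{for a.e.\ }\omega .
\end{equation}
\end{lm}
\textit{Proof.}
The probability measure $\mu=V\IQ$ is invariant for $S$, and $\eta\in L^1(\mu)$. Denote by $\underline f$ and $\overline f$ the lower and upper limits of $r^{-1}\sum_{j<r}S^jf$. For $f\in L^1(\mu)$, Hopf's theorem shows that they agree $\mu$-a.e.\ and have $\mu$-integral $\la V,f\ra$. The first step of the walk gives
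\begin{equation}
\label{firststep}
S^jf(\omega)=\sum_{y\sim0}p_\omega(0,y)\,S^{j+\ell(y)}f(\theta_y\omega),\qquad j\ge1 .
\end{equation}
If $f$ is bounded, \eqref{firststep} implies $P\underline f\le\underline f$ and $P\overline f\ge\overline f$. Integrating against $\IQ$ shows that equality holds a.e. By ergodicity both functions are constant $\IQ$-a.e., and the constants must equal $\la V,f\ra$.

Now put $\eta_K=(\eta-K)^+$. As $K\uparrow\infty$, the functions $\overline{\eta_K}$ decrease to a limit $u$. Since $\int\overline{\eta_K}\,d\mu=\int\eta_K\,d\mu\to0$, we have $u=0$ $\mu$-a.e. All the $S^j\eta_K$ are finite by Lemma~\ref{Lem_harm}, so \eqref{firststep} gives $\overline{\eta_K}(\omega)\ge p_\omega(0,y)\,\overline{\eta_K}(\theta_y\omega)$ for each open edge $\{0,y\}$. Hence the set $\{u=0\}$, which has positive $\IQ$-measure, is closed under the steps of $(\xi_k)$. It therefore has full measure. To conclude, let $K\to\infty$ in
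\[
\la V,\eta\wedge K\ra\le\underline\eta\le\overline\eta\le\la V,\eta\wedge K\ra+\overline{\eta_K}.
\]
\qed

When several directions are involved we write $H^v$ and $h^v_j$. We also put
\[
U=1+\sum_{v\in\Vc}V_v\in L^1(\IQ).
\]

\begin{df}
A measurable set $\G$ of environments is \emph{good} if $\IQ[\G]>0$ and, for every $v\in\Vc$, $H^v(\omega,r)/r\to\beta_v$ uniformly in $\omega\in\G$.
\end{df}

By Egorov's theorem there are good sets of measure arbitrarily close to $1$. Given a good set $\G$, we fix an integer $N\ge1$ such that $H^v(\omega,r)\ge r/2$ for all $\omega\in\G$, $v\in\Vc$ and $r\ge N$. The following maximal inequality takes the place of heat kernel bounds. It requires a good environment only at the final time.

\begin{lm}
\label{Lem_max}
Let $\G$ be good. $\IP$-a.s., for every $x\in\Cl$ and every stopping time $\tau$, the displacement $M_\tau=\max_{k\le\tau}\|X(k)-x\|$ satisfies
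\[
\Eo^x\big[M_\tau^2;\ \tau<\infty,\ \xi_\tau\in\G,\ M_\tau\ge3N\big]\le32\,\Eo^x\Big[\sum_{k<\tau}U(\xi_k)\Big].
\]
\end{lm}
\textit{Proof.}
Fix $v\in\Vc$ and let $a_j=h^v_j+h^{-v}_{-j}$. This function is nonnegative and vanishes on level $j$, and by \eqref{tanaka},
\[
\Lc a_j(y)=(V_v+V_{-v})(\theta_y\omega)\1{\ell(y)=j}.
\]
Apply optional stopping between the times $T_j\wedge\tau\wedge n$ and $\tau\wedge n$, and let $n\to\infty$. Fatou's lemma gives
\begin{equation}
\label{localtime}
\Eo^x\big[a_j(X(\tau));\ T_j\le\tau<\infty\big]\le\Eo^x\Big[\sum_{k<\tau}(V_v+V_{-v})(\xi_k)\1{\ell_k=j}\Big].
\end{equation}
Let $M^v=\max_{k\le\tau}(\ell_k-\ell_0)$. The set $J$ of the $M^v$ levels $\ell_0+1,\dots,\ell_0+M^v$ is entirely visited by time $\tau$. If $\xi_\tau\in\G$, then $a_j(X(\tau))\ge|\ell_\tau-j|/2$ whenever $|\ell_\tau-j|\ge N$. Wherever $\ell_\tau$ lies, $\sum_{j\in J}|\ell_\tau-j|\ge((M^v)^2-1)/4$, and the terms with $|\ell_\tau-j|<N$ contribute at most $N(N-1)$. So, if $\xi_\tau\in\G$ and $M^v\ge3N$,
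\[
\sum_{j\in J}a_j(X(\tau))\ge\frac12\Big(\frac{(M^v)^2}4-N^2\Big)\ge\frac{(M^v)^2}{16}.
\]
Now sum \eqref{localtime} over $j\in\Z$ and $v\in\Vc$, and use $M_\tau=\max_vM^v$.
\qed

The last lemma bounds the time that an excursion needs to find a good environment at a high level. Here $v$ is again fixed, and for an integer $r\ge1$ we set
\begin{equation}
\label{taur}
\tau_r=\inf\{k\ge0:\ \ell_k>r,\ \xi_k\in\G\}.
\end{equation}

\begin{lm}
\label{Lem_exc}
For a.e.\ $\omega\in\G$ with $V(\omega)>0$,
\[
\sup_{r\ge1}\ \frac1r\,\Eo\Big[\sum_{k<\tau_r\wedge\hat\tau}U(\xi_k)\Big]<\infty .
\]
\end{lm}
\textit{Proof.}
Consider a path of length $k<\tau_r\wedge\hat\tau$ ending at level $m$, and let $0=k_0<\dots<k_m=k$ be its last visits to the levels $0,\dots,m$. Let $j$ be the largest index with $\xi_{k_j}\in\G$. It exists because $\omega\in\G$, and $j\le r$ because $k<\tau_r$. We use the decomposition that proved \eqref{dual}, and sum over $j$ and $i=m-j$. Viewing indicators as multiplication operators, we obtain
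\[
\Eo\Big[\sum_{k<\tau_r\wedge\hat\tau}U(\xi_k)\Big]\le\sum_{j=0}^rS^{*j}\tilde U(\omega),\qquad\text{where }\ \tilde U={\mathbf 1}_\G\sum_{i\ge0}(S^*{\mathbf 1}_{\G^c})^iU .
\]
The function $\sum_{i\ge0}({\mathbf 1}_{\G^c}S)^i{\mathbf 1}_\G$ is the probability that the ladder chain ever visits $\G$, so it is at most $1$. By duality, $\la\tilde U\ra\le\la U\ra<\infty$. Since $\sum_{j=0}^rS^{*j}V=(r+1)V$, the claim follows from the Chacon--Ornstein theorem.
\qed

\section{Proof of the quenched CLT}
\label{s_quen}

In this section we prove Theorem~\ref{Theoquen}. Until its last paragraph, we assume that $\Sigma\ne0$. We fix a good set $\G$, and an environment $\omega$ for which the conclusions of Section~\ref{s_aux} hold, including \eqref{ergL1} for the functions ${\mathbf 1}_\G$, $U$ and $V_v$, $v\in\Vc$.

\begin{prop}
\label{Prop_tight}
The laws of $Z^n$ under $\Po$ are tight on $C(\R_+,\R^d)$.
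\end{prop}
\textit{Proof.}
The walk starts at $0$ and has bounded steps. By Aldous' criterion \cite{Ald}, it is enough to show that, for all $t_0,\eps>0$ and all stopping times $\varsigma_n\le t_0n$,
\begin{equation}
\label{aldous}
\lim_{\delta\downarrow0}\limsup_{n\to\infty}\Po\Big[\max_{k\le\delta n}\|X(\varsigma_n+k)-X(\varsigma_n)\|\ge\eps\sqrt n\Big]=0 .
\end{equation}
Let $\varrho_n$ be the minimum of $\varsigma_n+\lceil2\delta n\rceil$ and the first time $k\ge\varsigma_n+\delta n$ with $\xi_k\in\G$. By \eqref{ergL1} for ${\mathbf 1}_\G$, we have $\Po[\xi_{\varrho_n}\notin\G]\to0$. Apply the strong Markov property at $\varsigma_n$ and Lemma~\ref{Lem_max}. For large $n$, the probability in \eqref{aldous} is at most
\[
\Po[\xi_{\varrho_n}\notin\G]+\frac{32}{\eps^2n}\,\Eo\Big[\sum_{k<\lceil2\delta n\rceil}U(\xi_{\varsigma_n+k})\Big].
\]
By \eqref{ergL1} for $U$, this tends to $64\delta\la U\ra/\eps^2$.
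\qed

Let $Y$ be the limit in law of $Z^n$ along a subsequence. Martingale properties below refer to the filtration generated by all the coordinates of $Y$.

\begin{prop}
\label{Prop_super}
Let $v\in\Vc$, let $\varphi\in C_c^\infty(\R)$ be nonnegative, and put $\Phi(y)=\int_{-\infty}^y\varphi$. Then
\begin{equation}
\label{super}
\Phi(v\cdot Y(t))-\frac1{\beta_v}\int_0^t\varphi'(v\cdot Y(u))\,du
\end{equation}
is a supermartingale.
\end{prop}
\textit{Proof.}
Define on $\Cl$ the function
\[
\Phi_n=\frac1{\beta\sqrt n}\sum_{j\in\Z}\varphi\Big(\frac j{\sqrt n}\Big)(h_{j-1}-h_j)
=\frac1{\beta\sqrt n}\sum_{j\in\Z}\Big(\varphi\Big(\frac{j+1}{\sqrt n}\Big)-\varphi\Big(\frac j{\sqrt n}\Big)\Big)h_j .
\]
The first expression shows that $\Phi_n\ge0$. The second one and \eqref{tanaka} give, uniformly in $x$,
\begin{equation}
\label{LPhi}
\Lc\Phi_n(x)=\frac{V(\theta_x\omega)}{\beta n}\Big(\varphi'\big(\ell(x)/\sqrt n\big)+O(n^{-1/2})\Big).
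\end{equation}
Fix $K>0$. As $H(\cdot,r)$ is nondecreasing in $r$ and $\G$ is good, we have $h_j(x)=\beta(\ell(x)-j)^++o(\sqrt n)$ uniformly over $|j|=O(\sqrt n)$ and over the sites with $\theta_x\omega\in\G$ and $\|x\|\le K\sqrt n$. Replacing $h_j(x)$ by $\beta(\ell(x)-j)^+$ turns $\Phi_n(x)$ into the Riemann sum $n^{-1/2}\sum_{j\le\ell(x)}\varphi(j/\sqrt n)$. Therefore
\begin{equation}
\label{Phiconv}
\sup\Big\{\big|\Phi_n(x)-\Phi\big(\ell(x)/\sqrt n\big)\big|:\ x\in\Cl,\ \theta_x\omega\in\G,\ \|x\|\le K\sqrt n\Big\}\longrightarrow0 .
\end{equation}

Take $0\le s<t$. Let $\Psi\ge0$ be a bounded continuous functional of the path on $[0,s]$ that vanishes on paths of supremum norm at least $K-1$. Let $\varsigma_n$ and $\varrho_n$ be the first times $k\ge ns$ and $k\ge nt$, respectively, at which $\xi_k\in\G$, both truncated at $\lceil n(t+1)\rceil$. Put
\[
\Psi_n=\Psi(Z^n)\1{\xi_{\varsigma_n}\in\G,\ \|X(\varsigma_n)\|\le K\sqrt n}.
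\]
This variable is determined by the walk up to time $\varsigma_n$. The stopping times are bounded, so
\begin{equation}
\label{dynkin}
\Eo\big[\Psi_n\Phi_n(X(\varrho_n))\big]=\Eo\Big[\Psi_n\Big(\Phi_n(X(\varsigma_n))+\sum_{\varsigma_n\le k<\varrho_n}\Lc\Phi_n(X(k))\Big)\Big].
\end{equation}
By \eqref{ergL1}, $\varsigma_n/n\to s$ and $\varrho_n/n\to t$ in probability, and $\xi_{\varsigma_n},\xi_{\varrho_n}\in\G$ with probability tending to $1$. By tightness and \eqref{Phiconv}, which holds for every $K$, the differences
\[
\Psi_n-\Psi(Z^n),\qquad\Phi_n(X(\varsigma_n))-\Phi(v\cdot Z^n(s)),\qquad\Phi_n(X(\varrho_n))-\Phi(v\cdot Z^n(t))
\]
tend to $0$ in probability. The same is true of
\[
\sum_{\varsigma_n\le k<\varrho_n}\Lc\Phi_n(X(k))-\frac1\beta\int_s^t\varphi'(v\cdot Z^n(u))\,du .
\]
To see this, use \eqref{LPhi}, approximate $u\mapsto\varphi'(v\cdot Z^n(u))$ by step functions using tightness, and apply \eqref{ergL1} to $V$, recalling that $\la V\ra=1$.

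The variables on the right of \eqref{dynkin} are uniformly integrable. Indeed, $\Psi_n\Phi_n(X(\varsigma_n))$ is bounded by \eqref{Phiconv}, and the sum is at most a constant times $n^{-1}\sum_{k<n(t+1)}V(\xi_k)$, which converges in $L^1$. The variables on the left are nonnegative. Fatou's lemma along the subsequence gives
\[
E\big[\Psi(Y)\Phi(v\cdot Y(t))\big]\le E\Big[\Psi(Y)\Big(\Phi(v\cdot Y(s))+\frac1\beta\int_s^t\varphi'(v\cdot Y(u))\,du\Big)\Big].
\]
As $K$ and $\Psi$ are arbitrary, the proposition follows.
\qed

The inequality lost in Fatou's lemma is recovered by using the opposite direction.

\medskip\noindent
\textit{Proof of Theorem~\ref{Theoquen}.}
Fix $v\in\Vc$, and apply Proposition~\ref{Prop_super} to $-v$ and $y\mapsto\varphi(-y)$. It says that the process \eqref{super}, with $\beta_{-v}$ in place of $\beta_v$, is a submartingale. Let $\nu$ be the expected occupation measure of $v\cdot Y$ during $[0,1]$. Taking expectations at time $1$ in both statements gives
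\[
(\beta_v^{-1}-\beta_{-v}^{-1})\int\varphi'\,d\nu\ge0 .
\]
This applies to all translates of $\varphi$. So, if $\beta_v\ne\beta_{-v}$, the function $z\mapsto\int\varphi(y+z)\,\nu(dy)$ is monotone. For $\varphi\not\equiv0$ this is impossible, since the function vanishes at $\pm\infty$ and has a positive integral. Hence $\beta_v=\beta_{-v}$, and \eqref{super} is a martingale.

By linearity, \eqref{super} is a martingale for all $\varphi\in C_c^\infty(\R)$. Thus $v\cdot Y$ solves the martingale problem for $\beta_v^{-1}d^2/dy^2$, and is a Brownian motion of variance $2/\beta_v$ in the filtration of $Y$. This variance depends neither on the subsequence nor on $\omega$. Integrating over $\omega$ and comparing with \eqref{annealed}, we find
\begin{equation}
\label{slope}
2/\beta_v=v\cdot\Sigma v .
\end{equation}

Since $\Vc$ spans $\R^d$, the process $Y$ is a continuous martingale. Its quadratic variation matrix $[Y]$ satisfies $v\cdot([Y]_t-t\Sigma)v=0$ for $v\in\Vc$. For the other $v\in\{-1,0,1\}^d$ we have $\Sigma v=0$. Choose $i$ with $\Sigma_{ii}>0$. Then the homogeneous cubic polynomial
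\[
v\longmapsto(\Sigma v)_i\ \big(v\cdot([Y]_t-t\Sigma)v\big)
\]
vanishes on $\{-1,0,1\}^d$. Replacing each monomial $v_k^3$ by $v_k$ gives a polynomial with the same coefficients that also vanishes on this grid. It has degree at most $2$ in each variable, so it is zero. Since the first factor above is not zero, $[Y]_t=t\Sigma$. By L\'evy's characterization, $Y$ has the law of $W_\Sigma$. With Proposition~\ref{Prop_tight}, this proves the theorem when $\Sigma\ne0$.

Finally, let $\Sigma=0$. On $\Z^{d+1}$, give the edge $\{(x,k),(y,k)\}$ the conductance $\omega_{x,y}$, and the edge $\{(x,k),(x,k+1)\}$ the conductance $\pi_x\1{x\in\Cl}$. This environment is stationary and ergodic, and satisfies Conditions C and M. The first $d$ coordinates of its walk are $X(b_k)$, where $b_k$ counts the successes in $k$ independent trials with success probability $1/3$, independent of $X$. Its matrix in \eqref{annealed} is therefore ${\rm diag}(0,\dots,0,2/3)\ne0$. By the case already treated and $b_k/k\to1/3$, we get $Z^n\to0$ in $\Po$-probability for a.e.\ $\omega$.
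\qed

\section{Proof of Theorem~\ref{Theocond}}
\label{s_cond}

From now on $v=\be_1$, which belongs to $\Vc$ since $\sigma>0$. Thus $\ell_k=X_1(k)$ and $\Lambda_n=\{\hat\tau>n\}$. The function in Theorem~\ref{Theocond} is $V=V_{\be_1}$, and $\beta=2/\sigma^2$ by \eqref{slope}.

\subsection{Convergence of the conditioned walk}

Parts (i) and (ii) of the theorem on the set $\{V>0\}$ follow at once from the next statement.

\begin{prop}
\label{Prop_cond}
For a.e.\ $\omega$ with $V(\omega)>0$, and all bounded Lipschitz functionals $F$ on $C([0,1],\R^d)$,
\[
\lim_{n\to\infty}\sqrt n\,\Eo[F(Z^n);\Lambda_n]=\frac{\sigma V(\omega)}{\sqrt{2\pi}}\,E[F(W_\Sigma^+)].
\]
\end{prop}
\textit{Proof.}
By Theorem~\ref{Theoquen} and Egorov's theorem, there are good sets $\G$, of measure arbitrarily close to $1$, on which the Prokhorov distance between the laws of $Z^n$ and $W_\Sigma$ on $C([0,1],\R^d)$ tends to $0$ uniformly. It suffices to fix such a set, and to treat an environment $\omega\in\G$ with $V(\omega)>0$ for which the lemmas of Section~\ref{s_aux} hold.

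Let $\delta\in(0,1)$ and $\eps\in(0,\delta^3)$. We shall let $n\to\infty$, then $\eps\to0$, and then $\delta\to0$. With the notation \eqref{taur}, put
\[
r=\lceil\eps\sqrt n\rceil,\qquad\tau=\tau_r,\qquad A=\{\tau<\hat\tau\}.
\]
On $A$ we have $\xi_\tau\in\G$ and $M_\tau\ge\ell_\tau>r$. Apply Lemma~\ref{Lem_exc}, and Lemma~\ref{Lem_max} with the stopping time $\tau\wedge\hat\tau$. As soon as $\eps\sqrt n\ge3N$, they give
\begin{equation}
\label{basic}
\Eo\Big[\sum_{k<\tau\wedge\hat\tau}U(\xi_k)\Big]+\Eo[M_\tau^2;A]\le\gamma\eps\sqrt n ,
\end{equation}
where $\gamma$ depends on $\omega$ and $\G$, but not on $n$, $\eps$ or $\delta$. In particular, $\Eo[\tau\wedge\hat\tau]\le\gamma\eps\sqrt n$ and $\Eo[\ell_\tau;A]\le\gamma$.

\smallskip
\emph{Step 1: the mean height at time $\tau$.} We claim that
\begin{equation}
\label{mass}
\Eo[h_0(X(\tau));A]=V(\omega).
\end{equation}
By \eqref{tanaka}, $(h_0(X(k\wedge\hat\tau)))_{k\ge1}$ is a nonnegative martingale with mean $V(\omega)$. So the left side of \eqref{mass} is at most $V(\omega)$. For the converse, let $j\ge1$. The function $h_0-h_j$ is nonnegative, and $\Lc(h_0-h_j)(x)=-V(\theta_x\omega)\1{\ell(x)=j}$ on $\{\ell\ge1\}$. By optional stopping, for $\ell(x)\ge1$,
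\[
\Eo^x\Big[\sum_{k<T_0}V(\xi_k)\1{\ell_k=j}\Big]\le h_0(x)-h_j(x)\le h_0(x).
\]
Using \eqref{dual} and the strong Markov property at $\tau$, we deduce that
\[
V(\omega)=S^{*j}V(\omega)\le\Eo\Big[\sum_{k<\tau\wedge\hat\tau}V(\xi_k)\1{\ell_k=j}\Big]+\Eo[h_0(X(\tau));A].
\]
By \eqref{basic}, the first term on the right is summable in $j$, so it tends to $0$ as $j\to\infty$. This proves \eqref{mass}. Since $\G$ is good, $h_0(X(\tau))/\ell_\tau\to\beta$ uniformly on $A$ as $n\to\infty$. Hence
\begin{equation}
\label{height}
\lim_{n\to\infty}\Eo[\ell_\tau;A]=V(\omega)/\beta=\sigma^2V(\omega)/2 .
\end{equation}

\emph{Step 2: the initial piece is negligible.} Let
\[
B=A\cap\{\tau\le\delta n\}\cap\{M_\tau\le\eps^{1/3}\sqrt n\}.
\]
On $\Lambda_n\setminus B$, and also on $A\setminus B$, either $\tau\wedge\hat\tau>\delta n$, or else $A$ occurs and $M_\tau>\eps^{1/3}\sqrt n$. So \eqref{basic} and Markov's inequality give
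\begin{align}
\sqrt n\,\Po[\Lambda_n\setminus B]&\le\gamma\big(\eps/\delta+\eps^{1/3}\big),\label{err1}\\
\Eo[\ell_\tau;A\setminus B]&\le\frac{\Eo[M_\tau^2;A]}{\eps^{1/3}\sqrt n}+\eps^{1/3}\sqrt n\,\Po[\tau\wedge\hat\tau>\delta n]\le\gamma\big(\eps^{2/3}+\eps^{4/3}/\delta\big).\label{err2}
\end{align}

\emph{Step 3: restarting at time $\tau$.} For $y>0$ and $t\in(0,1]$, let
\[
D_t(y)=\Big\{w\in C([0,1],\R^d):\ \min_{s\le t}w_1(s)>-y\Big\},\qquad\alpha=\sigma^{-1}\sqrt{2/\pi}.
\]
A standard Brownian motion conditioned to stay above $-y$ on $[0,1]$ converges in law to $W^+$ as $y\downarrow0$ \cite[Theorem~2.1]{DIM}. Combining this with the reflection principle, we have for every bounded continuous functional $\Psi$,
\begin{equation}
\label{brown}
\lim_{y\downarrow0}\frac{P[W_\Sigma\in D_t(y)]}{\alpha y}=t^{-1/2},\qquad
\lim_{y\downarrow0}\frac{E[\Psi(W_\Sigma);\,W_\Sigma\in D_1(y)]}{\alpha y}=E[\Psi(W_\Sigma^+)].
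\end{equation}
Moreover, uniformly in $\omega'\in\G$ and $y\in[\eps,1]$,
\begin{equation}
\label{unif}
\lim_{n\to\infty}{\mathtt E}_{\omega'}\big[\Psi(Z^n);\,Z^n\in D_t(y)\big]=E\big[\Psi(W_\Sigma);\,W_\Sigma\in D_t(y)\big].
\end{equation}
Indeed, $Z^n$ converges in law to $W_\Sigma$ along any sequence of environments in $\G$, and the minimum of the first coordinate of $W_\Sigma$ on $[0,t]$ has no atoms.

We may assume that $|F|\le1$ and that $F$ is $1$-Lipschitz. On $B$, put
\[
y=\ell_\tau/\sqrt n\in[\eps,\eps^{1/3}],\qquad\tilde Z(t)=Z^n(\tau/n+t)-Z^n(\tau/n),\quad0\le t\le1 .
\]
Given the $\sigma$-field $\mathcal F_\tau$ of the walk up to time $\tau$, the process $\tilde Z$ has the law of $Z^n$ in the environment $\xi_\tau\in\G$. On $B$, the event $\Lambda_n$ contains $\{\tilde Z\in D_1(y)\}$ and is contained in $\{\tilde Z\in D_{1-\delta}(y)\}$. Also on $B$, since $\eps^{1/3}<\delta$,
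\[
|F(Z^n)-F(\tilde Z)|\le F_\delta(\tilde Z),\qquad\text{where }\ F_\delta(w)=2\wedge\Big(\delta+\sup_{|t-s|\le\delta}\|w(t)-w(s)\|\Big).
\]
Consequently, on $B$,
\[
\big|F(Z^n){\mathbf 1}_{\Lambda_n}-F(\tilde Z)\1{\tilde Z\in D_1(y)}\big|\le\1{\tilde Z\in D_{1-\delta}(y)\setminus D_1(y)}+F_\delta(\tilde Z)\1{\tilde Z\in D_1(y)}.
\]
Take conditional expectations, and use \eqref{unif} and then \eqref{brown}. As $y\ge\eps$, the error in \eqref{unif} is $o(y)$ when $n\to\infty$. We obtain, on $B$,
\[
\Big|\Eo\big[F(Z^n){\mathbf 1}_{\Lambda_n}\mid\mathcal F_\tau\big]-\alpha y\,E[F(W_\Sigma^+)]\Big|\le\alpha y\,\Delta_{n,\eps,\delta},
\]
where the numbers $\Delta_{n,\eps,\delta}$ do not depend on the path and satisfy
\[
\limsup_{\eps\downarrow0}\limsup_{n\to\infty}\Delta_{n,\eps,\delta}\le(1-\delta)^{-1/2}-1+E[F_\delta(W_\Sigma^+)].
\]
The right side tends to $0$ with $\delta$. Integrating over $B$ and using \eqref{err1},
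\[
\Big|\sqrt n\,\Eo[F(Z^n);\Lambda_n]-\alpha\,E[F(W_\Sigma^+)]\,\Eo[\ell_\tau;B]\Big|\le\gamma\big(\eps/\delta+\eps^{1/3}+\alpha\Delta_{n,\eps,\delta}\big).
\]
The proposition now follows from \eqref{height} and \eqref{err2}, since $\alpha\sigma^2/2=\sigma/\sqrt{2\pi}$.
\qed

\subsection{The set where $V$ vanishes}

We prove (iii). Let $s_k=S^k{\mathbf 1}_{\{V>0\}}$. Since $V\IQ$ is invariant for $S$, we have $s_k=1$ a.e.\ on $\{V>0\}$. In particular $s_1\ge s_0$, so $s_k$ is nondecreasing in $k$. By Lemma~\ref{Lem_growth}, $s_k\uparrow1$ a.e. By \eqref{dual}, $\Eo[\hat\tau]=\sum_{j\ge0}S^{*j}1$, and therefore
\[
\big\la\Eo[\hat\tau],\,s_k{\mathbf 1}_{\{V=0\}}\big\ra=\sum_{j\ge0}\la S^{*j}1,s_k-s_0\ra=\sum_{j\ge0}\la s_{j+k}-s_j\ra\le k .
\]
As $k$ is arbitrary, $\Eo[\hat\tau]<\infty$ a.e.\ on $\{V=0\}$. This is (iii). It implies $n\Po[\Lambda_n]\to0$, which gives (i) on $\{V=0\}$.

Suppose now that $\{x_1>0\}$ contains a.s.\ at most one infinite open cluster. The function $h_0$ is nonnegative, harmonic on $\Cl\cap\{x_1>0\}$, and zero on $\{x_1\le0\}$. So on each open cluster of the half-space contained in $\Cl$, it is either positive or identically zero. By the maximum principle it is zero on the finite ones. By stationarity, for every $r\ge1$,
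\[
\IP[h_0\not\equiv0]\ge\IP\big[H(\theta_x\omega,r)>0\text{ for some }x\in\Cl\text{ with }x_1=0\big].
\]
The right side tends to $1$ as $r\to\infty$, by \eqref{growth} and because $\Cl$ meets every level. Hence the half-space a.s.\ has an infinite cluster, and $h_0$ is positive exactly on it. Finally, \eqref{tanaka} at the origin shows that $V(\omega)=p_\omega(0,\be_1)h_0(\be_1)$ if the edge $\{0,\be_1\}$ is open, and that $V(\omega)=0$ otherwise. This completes the proof of Theorem~\ref{Theocond}.
\qed

\subsection{Sharpness of the moment condition}
\label{s_sharp}

Let $(\zeta_k)_{k\in\Z}$ be i.i.d.\ with any law on $[1,\infty)$ of infinite mean. Set $\omega_{x,x+\be_1}=1$, and $\omega_{x,x+\be_i}=\zeta_{x_1}$ for $i\ge2$. This environment is stationary, ergodic and bounded from below. We show that, for a.e.\ $\omega$, the first coordinate of $Z^n$ tends to zero under $\Po[\,\cdot\mid\Lambda_n]$.

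The process $X_1$ is a simple random walk with geometric holding times, so $\Po[T_m<\hat\tau]=1/(\pi_0m)$. Moreover, $\pi_0\Po[\Lambda_n]=\Po^{\be_1}[T_0\ge n]$ is nondecreasing in each $\zeta_k$.

Replace $\zeta_k$ by $\zeta_k\wedge K$, and denote the resulting weight of the origin by $\pi_0^K$. In the truncated model $X_1$ is a martingale, and $\sigma^2=2/\IE[\pi_0^K]$. The functions $w_m$ in the proof of Lemma~\ref{Lem_inv} all equal $\IE[\pi_0^K]/\pi_0^K$, and so does $V$. By Theorem~\ref{Theocond}\,(i) and monotonicity, the original model satisfies
\[
\liminf_{n\to\infty}\sqrt n\,\pi_0\Po[\Lambda_n]\ge\big(\IE[\pi_0^K]/\pi\big)^{1/2}\qquad\text{a.s.}
\]
Letting $K\to\infty$ gives $\sqrt n\,\Po[\Lambda_n]\to\infty$. Hence, for every $\eps>0$,
\[
\Po\Big[\max_{k\le n}X_1(k)\ge\eps\sqrt n\ \Big|\ \Lambda_n\Big]\le\frac1{\pi_0\,\eps\sqrt n\,\Po[\Lambda_n]}\longrightarrow0 .
\]
So in this example $\Po[\Lambda_n]$ is not of order $n^{-1/2}$, and the diffusive limit is not a meander.

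\end{document}
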